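\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Vint}{\V^{\mathrm{int}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\title[Integral points on complements of random hypersurfaces]
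{Integral points on\\ complements of random hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over any given ring of $S$-integers, almost every complement of
$n+1$ hypersurfaces in $\PP^n$ of total degree at least $n+2$ has no integral point.
Over $\Q$ and in large degree, we also obtain an asymptotic formula
for the number of complements that have one.
The results are unconditional and put no bound on the height of the points.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $D\subset\PP^n$ be a simple normal crossing divisor of degree at least $n+2$
over a number field. The Lang--Vojta conjecture predicts that, for every finite set $S$
of places, the $S$-integral points of $\PP^n\setminus D$ are not Zariski dense.
When $D$ has at least $n+2$ components, this follows from the unit equation
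(see \cite{Vojta}). When $D$ has $n+1$ components, the complement is a ramified cover of
$\Gm^n$, and the conjecture is open, already for a conic and two lines in the plane.
Its analogues for entire curves and over function fields are treated in
\cite{NWY,CZ,GNSW}. Over number fields, Hilbert irreducibility for tori \cite{Zannier}
gives many $S$-unit points that do not lift to the cover,
but it does not determine those that do.

One may ask instead what happens for most $D$.
For rational points on hypersurfaces, Poonen and Voloch \cite{PV} conjectured that
almost all Fano hypersurfaces satisfy the Hasse principle, and that almost all
hypersurfaces of general type have no point at all.
Browning, Le Boudec and Sawin \cite{BBS} proved the first statement,
leaving aside cubic surfaces. The second is open.
First moment estimates such as those of Le Boudec \cite{leBoudec} and
Matsuzawa and Suzuki \cite{MS} count the equations satisfied by each point.
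They therefore see only points whose height is bounded by a power of the height
of the equation, and the difficulty is to exclude all the larger ones.

In this paper we solve the analogue of the second problem for complements of $n+1$
hypersurfaces. We begin with the family that we consider.

\begin{definition}\label{def:family}
Let $X\subset\PP^m_{\Q}$ be a geometrically integral projective variety of dimension
$n\ge1$. Let $d_0,\dots,d_n$ be positive integers, not all equal to $1$.
\begin{enumerate}
\item
Let $\V\simeq\Z^N$ be the group of tuples $f=(f_0,\dots,f_n)$, where
$f_i\in\Z[T_0,\dots,T_m]$ is a form of degree $d_i$.
With the Euclidean norm of the coefficients, put
\[
\V(A)\coloneqq\{f\in\V\mid\|f\|\le A\},\qquad
U_f\coloneqq X\setminus\{f_0\cdots f_n=0\}.
\]
\item
Put $d_i'=d_i/\gcd(d_0,\dots,d_n)$. Let $G\simeq\Gm^n$ be the quotient of $\Gm^{n+1}$
by the subtorus $\{(\lambda^{d_0'},\dots,\lambda^{d_n'})\}$.
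The tuple $f$ defines a morphism $\phi_f\colon U_f\to G$.
\item
Let $K$ be a number field and $S$ a finite set of places of $K$ containing the
archimedean ones. A point $x\in U_f(K)$ is \emph{$S$-integral} if
$\phi_f(x)\in G(\cO_S)$. Put
\[
\Vint(A;K,S)\coloneqq\{f\in\V(A)\mid\text{$U_f(K)$ contains an $S$-integral point}\}.
\]
\end{enumerate}
\end{definition}

Thus $x$ is $S$-integral when all Laurent monomials of degree zero in the $f_i$
take $S$-unit values at $x$. This holds in particular if $x$ does not meet
$f_0\cdots f_n=0$ modulo any prime outside $S$. For $X=\PP^n$, the converse holds
once $S$ contains the primes dividing the resultant of $f$, and our assumption on
the degrees says exactly that a general $U_f$ is of log general type.

\begin{theorem}\label{thm:density}
For every number field $K$, there is $\delta>0$ with the following property.
Let $X,d_0,\dots,d_n$ be as in Definition~\ref{def:family}.
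For $A\ge3$ and $\#S\le(\log A)^{\delta}$, we have
\[
\#\Vint(A;K,S)\ll A^{N-\delta},
\]
where the implicit constant depends only on $X,d_0,\dots,d_n$ and $K$.
In particular, for fixed $K$ and $S$, the variety $U_f$ has no $S$-integral point
for $100\%$ of the tuples $f$.
\end{theorem}

\begin{remark}
The exceptional set depends on $K$ and $S$, as it must, since any rational point
becomes integral when $S$ is enlarged. So Theorem~\ref{thm:density} proves the
Lang--Vojta prediction over each ring $\cO_S$ for almost all $f$.
It does not prove it for a given $f$ over all such rings.
\end{remark}

We next count the exceptions. Suppose that $X=\PP^n$ and that all $d_i$ are equal to $d$,
so that $G$ is the standard torus in $\PP^n$.
For $x\in\PP^n(\Q)$ with primitive integral coordinates $\bx$, put $H(x)=\|\bx\|$,
and let $\nu(\bx)$ be the vector of all monomials of degree $d$ in $\bx$.
Let $V_r$ be the volume of the unit ball in $\R^r$.

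\begin{theorem}\label{thm:asymptotic}
There is an absolute constant $C_0$ with the following property.
Let $X=\PP^n$ and $d_0=\dots=d_n=d\ge C_0n^2$. For every fixed $S$, we have
\[
\#\Vint(A;\Q,S)=\bigl(C_{d,n}(S)+o(1)\bigr)A^{N-n}\qquad(A\to\infty),
\]
where
\[
C_{d,n}(S)\coloneqq V_{N-n}
\sum_{x\in\PP^n(\Q)}\frac{1}{\|\nu(\bx)\|^{n}}
\sum_{a\in G(\Z_S)}\frac{1}{H(a)}.
\]
\end{theorem}

\begin{remark}
Both series converge, because $dn>n+1$ and $G(\Z_S)$ has only $(\log M)^{O(1)}$
points of height at most $M$. The term indexed by $(x,a)$ counts the tuples with
$\phi_f(x)=a$. Theorem~\ref{thm:asymptotic} thus says that almost every $U_f$
with an integral point has a small one.
\end{remark}

Theorem~\ref{thm:density} is not explained by local insolubility,
as the second part of the next statement shows.

\begin{corollary}
Let $X=\PP^n$, and let $\delta$ be the constant of Theorem~\ref{thm:density} for $K=\Q$.
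\begin{enumerate}
\item
For all but $O(A^{N-\delta})$ tuples $f\in\V(A)$, every non-zero value of
$f_0\cdots f_n$ on $\Z^{n+1}$ has a prime factor larger than $(\log A)^{\delta}$.
\item
For a positive proportion of the tuples $f$, the scheme
$\PP^n_{\Z}\setminus\{f_0\cdots f_n=0\}$ has a real point and a $\Z_p$-point for every $p$.
For fixed $K$ and $S$, it has no $\cO_S$-point for $100\%$ of these tuples.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), let $S$ consist of $\infty$ and the primes up to $(\log A)^\delta$.
For (2), consider the tuples of primitive forms such that
$f_i\equiv T_0^{d_i}\pmod p$ for all $i$ and all $p\le\sum_i d_i$.
They have positive density. The product $f_0\cdots f_n$ is non-zero at some point of
$\PP^n(\F_p)$: for $p\le\sum_i d_i$ by the congruences, and for larger $p$ because
it is a non-zero form of degree less than $p$. Such a point lifts to $\Z_p$,
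and real points clearly exist. Now apply Theorem~\ref{thm:density}.
\end{proof}

The proofs use a large set of primes $p$ for which the numbers $p-1$ have a small least
common multiple, so that the $S$-units fall into few classes modulo all of them.
This device is not new. It goes back to the study of small values of Carmichael's
function \cite{EPS}, and Bert\'ok and Hajdu \cite{BH} used it for linear equations
in $S$-units with a varying constant term. It also underlies the Mordell--Weil sieve
\cite{BS} and Poonen's heuristic for it \cite{Poonen}.
Combined with a local estimate and a weight of Selberg type,
it gives Theorem~\ref{thm:density}.

For Theorem~\ref{thm:asymptotic} we must save more than $A^n$, which requires moduli
much larger than $A$. We show in Section~\ref{sec:key} that the values of a form at
a set of points modulo such a modulus are still equidistributed, unless the points
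satisfy equations of small degree and height. The only significant failure comes from
the reductions of a single small rational point, and it produces the main term.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notations and conventions}

The letters $p$ and $\ell$ denote primes. Points $x,a\in\PP^n(\Q)$ are represented by
primitive integral vectors $\bx,\ba$. For each point $z$ of a projective space over
$\F_p$, we fix a coordinate vector $\bz$.
We often use that forms of degree at least $j-1$ take arbitrary prescribed values
at $j$ distinct points.

For a form $h$, we write $\|h\|$ for the Euclidean norm of its coefficients and
$|h|_1$ for the sum of their absolute values.
Gelfond's inequality \cite[Section~1.6]{BG} states that
$\|h_1h_2\|\asymp\|h_1\|\|h_2\|$ for forms of bounded degree in a fixed number of variables.
We put $\ee(\alpha)=\exp(2\pi i\alpha)$, and $|\alpha|_{\R/\Z}$ is the distance from
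$\alpha$ to $\Z$.

For a lattice $\Lambda$ in a Euclidean space, $\lambda(\Lambda)$ is its largest
successive minimum, and $\Lambda(A)$ is the set of its vectors of norm at most $A$.

Implicit constants may depend on $X$, the degrees and the number fields under
consideration. From Section~\ref{sec:key} on, they may also depend on $S$.
The symbol $A^{o(1)}$ stands for a quantity that is $O_\varepsilon(A^\varepsilon)$
for every $\varepsilon>0$. An example is $C^k$ with $C$ fixed and
$k\ll\log A/\log\log A$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on geometry of numbers}

Let $\Lambda$ be a lattice of rank $r$ with $\lambda(\Lambda)\le A$.
It has a fundamental domain of diameter $O_r(\lambda(\Lambda))$.
Hence every ball of radius $A$ in its real span contains
\begin{equation}\label{eq:ball}
\frac{V_rA^r}{\det\Lambda}\biggl(1+O_r\Bigl(\frac{\lambda(\Lambda)}{A}\Bigr)\biggr)
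\end{equation}
points of $\Lambda$.

In the rest of this section, let $X=\PP^n$ and $d_i=d$ for all $i$.
For $x,a\in\PP^n(\Q)$, put
\[
\Lambda_{x,a}\coloneqq\{f\in\V\mid f(\bx)\in\Z\ba\}.
\]
This lattice is built from the lattice of forms vanishing at $x$, which is the basic
object of \cite{leBoudec,BBS,MS}. The two facts about the latter that we use
can be found in \cite[Lemmas~4 and~5]{leBoudec} and \cite[Section~3]{MS}.

\begin{lemma}\label{lem:lattice}
The lattice $\Lambda_{x,a}$ is primitive of rank $N-n$, and
\[
\det\Lambda_{x,a}=\|\nu(\bx)\|^nH(a),\qquad
\lambda(\Lambda_{x,a})\ll H(x)+H(a).
\]
If $H(x)\le A$, then
\begin{equation}\label{eq:upper}
\#\Lambda_{x,a}(A)\ll\frac{A^{N-n}}{\|\nu(\bx)\|^n}\Bigl(\frac1{H(a)}+\frac1A\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Since $\nu(\bx)$ is primitive, evaluation at $\bx$ maps $\V$ onto $\Z^{n+1}$.
This gives the first assertion. The integral forms of degree $d$ vanishing at $x$ form a
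lattice of determinant $\|\nu(\bx)\|$. Its real span is generated by the monomial multiples
of the forms $x_iT_j-x_jT_i$, which have norm at most $H(x)$.
So the kernel $\Lambda_0\subset\V$ of the evaluation satisfies
$\det\Lambda_0=\|\nu(\bx)\|^{n+1}$ and $\lambda(\Lambda_0)\le H(x)$.

For $j\in\Z$, the real affine space $f(\bx)=j\ba$ is at distance
$|j|H(a)/\|\nu(\bx)\|$ from the origin, and its integral points form a coset of $\Lambda_0$.
The case $j=1$ gives the determinant and the bound for $\lambda(\Lambda_{x,a})$.
Only $O(1+A\|\nu(\bx)\|/H(a))$ of the cosets meet $\V(A)$.
By \eqref{eq:ball}, each does so in $O(A^{N-n-1}/\det\Lambda_0)$ points.
This proves \eqref{eq:upper}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary lemmas on primes}

Let $F/\Q$ be a finite Galois extension and $\mathcal C$ a conjugacy class of its
Galois group. Let $\pi_{\mathcal C}(y;q)$ be the number of unramified primes $p\le y$
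with Frobenius class $\mathcal C$ and $p\equiv1\pmod q$.
We use the following weak form of the Bombieri--Vinogradov theorem of Murty and Murty.

\begin{theorem}[Murty--Murty \cite{MM}]\label{thm:MM}
There is $\theta\in(0,\frac13]$, depending only on $F$, such that
\[
\sum_{\substack{q\le y^{2\theta}\\ F\cap\Q(\zeta_q)=\Q}}
\biggl|\pi_{\mathcal C}(y;q)-\frac{\#\mathcal C}{[F:\Q]}\frac{\pi(y)}{\varphi(q)}\biggr|
\ll_F\frac{y}{(\log y)^2}.
\]
\end{theorem}

\begin{lemma}\label{lem:primes}
There is $\eta\in(0,1)$, depending only on $F$, with the following property.
For every large $B$, there is a set $\cP(B)$ of at least $(\log B)^{1+\eta}$ primes
in the interval $[(\log B)^{1+\eta},(\log B)^2]$, all with Frobenius class $\mathcal C$,
such that
\[
\operatorname{lcm}\{p-1\mid p\in\cP(B)\}\le\exp\bigl((\log B)^{1-\eta}\bigr).
\]
\end{lemma}

\begin{proof}
Put $\eta=\theta/4$ and $y=(\log B)^{1+\theta/2}$.
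Every large prime $q$ satisfies $F\cap\Q(\zeta_q)=\Q$.
By Theorem~\ref{thm:MM} and Mertens' theorem, the sum of $\pi_{\mathcal C}(y;q)$
over the primes $q\in(y^\theta,y^{2\theta}]$ is $\gg y/\log y$.
Each $p$ is counted at most $1/\theta$ times.
Let $\cP(B)$ consist of the primes so counted that exceed $y/\log y$.
There are $\gg y/\log y$ of them.

If $p\in\cP(B)$, every prime factor of $p-1$ is at most
$\max(y^{2\theta},y^{1-\theta})=y^{1-\theta}$. The least common multiple is therefore
at most $\exp(y^{1-\theta}\log y)$, and $y^{1-\theta}\le(\log B)^{1-\theta/2}$.
\end{proof}

Let $K\subset F$. Suppose that above each $p$ in a subset $\cP\subset\cP(B)$ we have
chosen a prime of $K$ of degree one that is not in $S$.
Since $\cO_S^\times$ is generated by $\#S$ elements, we obtain
\begin{equation}\label{eq:classes}
\#\operatorname{Im}\Bigl(G(\cO_S)\to\prod_{p\in\cP}G(\F_p)\Bigr)
\le\exp\bigl(n\,\#S\,(\log B)^{1-\eta}\bigr).
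\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Local densities}

Let $X_p$ be the fibre at $p$ of the closure of $X$ in $\PP^m_{\Z}$.
For large $p$, it is geometrically integral, with the same dimension and degree as $X$.

\begin{definition}
Let $u\in G(\F_p)$ be represented by $(u_0,\dots,u_n)\in(\F_p^\times)^{n+1}$. Put
\[
C_u\coloneqq\{(\lambda^{d_0'}u_0,\dots,\lambda^{d_n'}u_n)\mid\lambda\in\F_p\},\qquad
R_{p,u}(f)\coloneqq\#\{z\in X_p(\F_p)\mid f(\bz)\in C_u\}.
\]
\end{definition}

The set $C_u$ has exactly $p$ elements, one of which is $0$.
The number $R_{p,u}(f)$ depends only on $u$ and on $f$ modulo $p$.

\begin{lemma}\label{lem:reduction}
Let $x\in U_f(K)$ be $S$-integral, let $\mathfrak p\notin S$ be a prime with residue field
$\F_p$, and let $u$ be the reduction of $\phi_f(x)$. Then $R_{p,u}(f)\ge1$.
\end{lemma}

\begin{proof}
Choose coordinates $\bx$ that are primitive at $\mathfrak p$.
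Since the $d_i'$ are coprime, the map $\Gm^{n+1}\to G$ splits.
So $f_i(\bx)=\lambda^{d_i'}u_i$ with $\lambda\in K^\times$ and $u_i\in\cO_S^\times$.
Then $\lambda$ is integral at $\mathfrak p$, and we reduce modulo $\mathfrak p$.
\end{proof}

\begin{lemma}\label{lem:local}
There is $c>0$ such that, for all large $p$ and all $u\in G(\F_p)$,
the proportion of $f\in\V/p\V$ with $R_{p,u}(f)=0$ is at least $c$.
\end{lemma}

\begin{proof}
Let $f$ be uniformly distributed in $\V/p\V$, and write $R=R_{p,u}(f)$.
By the Lang--Weil estimate \cite{LW}, we have $\#X_p(\F_p)=p^n+O(p^{n-1/2})$.
Hence $\E R=1+O(p^{-1/2})$. Since $1_{R=0}-1_{R\ge2}\ge1-R$,
it suffices to show that $\Pr(R\ge2)\gg1$.

Let $\Delta$ be the set of tuples over $\overline{\F}_p$ with a common zero on $X_p$.
It is the fibre of a closed subset of $\mathbb A^N_{\Z}$,
so it is defined by equations of bounded degree.
Put $L=d_0\cdots d_n$. If $f\notin\Delta$, the forms $f_i^{L/d_i}$ define a finite
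morphism $X_p\to\PP^n$, and the points counted by $R$ lie in one fibre.
B\'ezout's theorem then gives $R\le L^n\deg X$.

Let $z,z'\in X_p(\F_p)$ be distinct, and let $v,v'\in C_u\setminus\{0\}$.
The equations $f(\bz)=v$ and $f(\bz')=v'$ define an affine space $W$ of codimension $2n+2$.
We claim that $W\not\subset\Delta$. A common zero $y\in X_p(\overline{\F}_p)$
is different from $z$ and $z'$. If $y$ is not on the line $zz'$, or if all $d_i\ge2$,
the condition $f(y)=0$ has codimension $n+1$ in $W$, and such $y$ form a set of dimension
at most $n$. Suppose instead that $y$ is on the line and that $d_j=1$ for some $j$.
The restriction of $f_j$ to the line is non-zero and is the same for all $f\in W$,
so there is only one candidate for $y$. A form $f_i$ with $d_i\ge2$ need not vanish there.
This proves the claim.

It follows that $\Delta$ contains a proportion $O(1/p)$ of $W(\F_p)$.
Summing over $z,z',v,v'$, we get
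\[
\E\bigl(R(R-1)1_{f\notin\Delta}\bigr)\ge1+O(p^{-1/2}).
\]
Since $R$ is bounded outside $\Delta$, we conclude that $\Pr(R\ge2)\gg1$.
\end{proof}

For large degrees we can use Bonferroni's inequality instead. For an integer $R\ge0$, put
\begin{equation}\label{eq:beta}
\beta(R)\coloneqq1-R+\binom R2-\binom R3=-\frac{(R-1)(R-2)(R-3)}6.
\end{equation}
Then $\beta(0)=1$, and $\beta(R)\le0$ for $R\ge1$.

\begin{lemma}\label{lem:local2}
Let $X=\PP^n$ and $d_i=d\ge3$ for all $i$. Let $p$ be large in terms of $n$,
let $u\in G(\F_p)$, and let $x,a\in\PP^n(\Q)$ with $a\not\equiv u\pmod p$.
Then the proportion of $f\in\Lambda_{x,a}/p\Lambda_{x,a}$ with $R_{p,u}(f)=0$
is at least $\frac14$.
\end{lemma}

\begin{proof}
By primitivity, $\Lambda_{x,a}/p\Lambda_{x,a}$ is the space of $f\in\V/p\V$ with
$f(\bx)\in\F_p\ba$. The reduction of $x$ is counted by $R_{p,u}(f)$ only if $f(\bx)=0$,
which has probability $1/p$. Let $R'$ be the number of other points counted.
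The values of $f$ at any three other points are independent and uniformly distributed,
so $\E\binom{R'}{j}=1/j!+O(1/p)$ for $j\le3$. Hence
$\Pr(R'=0)\ge\E\beta(R')=\frac13+O(1/p)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sieving lattice points and proof of the density theorem}

\begin{lemma}\label{lem:sieve}
Let $c,\eta\in(0,1)$ and $B\ge3$. Consider
\begin{itemize}
\item a lattice $\Lambda$ of rank $r$ with $\lambda(\Lambda)\le A/B^2$;
\item a set $\cP$ of at least $\frac14(\log B)^{1+\eta}$ primes, all at most $(\log B)^2$;
\item for each $p\in\cP$, a subset $\Omega_p\subset\Lambda/p\Lambda$
of density $\omega_p\ge c$.
\end{itemize}
Then
\[
\#\{f\in\Lambda(A)\mid\text{$f\bmod p\notin\Omega_p$ for all $p\in\cP$}\}
\ll B^{-\eta/5}\frac{A^r}{\det\Lambda},
\]
where the implicit constant depends only on $c,\eta,r$.
\end{lemma}

\begin{proof}
By \eqref{eq:ball}, we may assume that $B$ is large. Put
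$k=\lfloor\log B/(4\log\log B)\rfloor$ and $t=\lceil(\log B)^\eta\rceil$.
Choose disjoint subsets $\cP_1,\dots,\cP_k\subset\cP$ with $t$ elements each.
The function $w_p=1-\omega_p^{-1}1_{\Omega_p}$ has mean zero and satisfies $|w_p|\le1/c$.
Put
\begin{equation}\label{eq:weight}
W\coloneqq\prod_{j=1}^k\Bigl(\frac1t\sum_{p\in\cP_j}w_p\Bigr)^2
=\frac1{t^{2k}}\sum_{\bp}W_{\bp},\qquad
W_{\bp}\coloneqq\prod_{j=1}^kw_{p_j}w_{p_j'},
\end{equation}
where $\bp=(p_j,p_j')_j$ runs over $\prod_j\cP_j^2$.
Then $W\ge0$, and $W=1$ on the set to be counted.

The function $W_{\bp}$ is bounded by $c^{-2k}$ and is periodic modulo $q\Lambda$
for some $q\le(\log B)^{4k}\le B$. By the Chinese remainder theorem, its mean is zero
unless $p_j=p_j'$ for all $j$. Applying \eqref{eq:ball} to the cosets of $q\Lambda$, we get
\[
\sum_{f\in\Lambda(A)}W(f)\ll c^{-2k}\bigl(t^{-k}+B^{-1}\bigr)\frac{A^r}{\det\Lambda}.
\]
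The lemma follows, since $c^{-2k}=B^{o(1)}$ and $t^{-k}\le B^{-\eta/4+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We may assume that $A$ is large. Apply Lemma~\ref{lem:primes} to the Galois closure of $K$,
with $\mathcal C=\{1\}$ and $B=A^{1/2}$. Put $\delta=\eta/11$.
Remove from $\cP(B)$ the primes lying below $S$, and choose a prime of $K$ above each
remaining one. At least half of the primes remain.
By \eqref{eq:classes}, the elements of $G(\cO_S)$ fall into $A^{o(1)}$ classes
modulo the chosen primes.

Let $f\in\Vint(A;K,S)$. By Lemma~\ref{lem:reduction}, one of these classes $u$ satisfies
$R_{p,u}(f)\ge1$ for all remaining $p$. For a given class, Lemmas~\ref{lem:local}
and~\ref{lem:sieve} show that there are $O(A^{N-\eta/10})$ such $f$.
We now sum over the classes.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Key lemmas}\label{sec:key}

From now on, let $X=\PP^n$, $K=\Q$ and $d_i=d$ for all $i$.
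We fix $S$ and write $\Gamma=G(\Z_S)\subset\PP^n(\Q)$.
Unless stated otherwise, $\eta$ and $\cP(B)$ are given by Lemma~\ref{lem:primes} with $F=\Q$.
For large $B$, the set $\cP(B)$ is disjoint from $S$. Put
\[
\kappa\coloneqq\lceil3(n+2)/\eta\rceil,\qquad b\coloneqq13\kappa,\qquad
e\coloneqq\lfloor d/3\rfloor.
\]
Since $\eta$ is an absolute constant, we can choose $C_0$ so that $d\ge C_0n^2$ implies
\begin{equation}\label{eq:degree}
e\ge4(b+1)(n+1)\quad\text{and}\quad d\ge20n(n+2).
\end{equation}
Let $A$ be large, let $\ell$ be a prime in $[A^{(n+2)/d},2A^{(n+2)/d}]$,
and put $Y=A/\ell$. Then
\begin{equation}\label{eq:Y}
Y\gg A^{19/20}\quad\text{and}\quad Y^{-n}\ll A^{-n+1/20}.
\end{equation}
We write $\mathcal M_j$ for the group of integral forms of degree $j$ in $T_0,\dots,T_n$.

\subsection{Degenerate configurations}

\begin{definition}
For a finite subset $Z$ of $\bigsqcup_{p\in\cP(A)}\PP^n(\F_p)$, let $p_z$ be the prime
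below $z\in Z$, and put $q(Z)=\prod_{z\in Z}p_z$.
\begin{enumerate}
\item
We call $Z$ a \emph{configuration} if it has at most six points above each prime
and $q(Z)\le Y^b$.
\item
For $\tau\in\prod_{z\in Z}\F_{p_z}$, define
\[
\chi_\tau\colon\mathcal M_d\to\R/\Z,\qquad
\chi_\tau(h)=\sum_{z\in Z}\frac{\tau_zh(\bz)}{p_z}.
\]
We call $\tau$ \emph{short} if $|\chi_\tau(h)|_{\R/\Z}\le1/Y$ for every monomial $h$.
Let $\rho(Z)$ be the number of short $\tau$ divided by $q(Z)$.
\item
A non-empty configuration $Z$ is \emph{degenerate} if, for each $z\in Z$,
there is a short $\tau$ with $\tau_z\ne0$.
\end{enumerate}
\end{definition}

A configuration has $O(\log A)$ elements, so every prime in $\cP(A)$ exceeds $\#Z$.

\begin{lemma}\label{lem:inverse}
Let $Z$ be degenerate, and let $0\le i<j\le n$. There is a primitive binary form
$P_{ij}\in\Z[T_i,T_j]$ that vanishes on $Z$ and satisfies
\[
1\le\deg P_{ij}\le b,\qquad
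\rho(Z)\ll Y^{-\deg P_{ij}+o(1)}\|P_{ij}\|^{-e/2}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the set of forms $h\in\Z[T_i,T_j]$ of degree $e$ that vanish on $Z$
and satisfy $|h|_1\le Y/4$. By the pigeonhole principle,
$\#\mathcal H\gg Y^{e+1}/q(Z)\ge Y^{e+1-b}$. In particular, $\mathcal H\ne\{0\}$.
Let $P$ be a primitive greatest common divisor in $\Q[T_i,T_j]$ of its elements,
and put $r=\deg P$. Gauss's lemma and Gelfond's inequality give $\|P\|\ll Y$ and
\begin{equation}\label{eq:H}
\#\mathcal H\ll(Y/\|P\|)^{e+1-r}.
\end{equation}
Comparing the two estimates, we find that $r\le b$.

\textbf{Step 1.} We show that $P(\bz)=0$ or $z_i=z_j=0$ for each $z\in Z$.
Take a short $\tau$ with $\tau_z\ne0$. Lift $\chi_\tau$ to a homomorphism
$v\colon\mathcal M_d\to\Q$ whose values on monomials are at most $1/Y$ in absolute value.
If $h\in\mathcal H$ and $h'$ is a monomial of degree $d-e$, then $v(hh')$ is an integer
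of absolute value at most $1/4$. So $v(hh')=0$.

The $\Q$-span of $\mathcal H$ contains $Ph_1$ and $Ph_2$ for some coprime binary forms
$h_1,h_2$ of degree $e-r$. The ideal that $h_1,h_2$ generate in $\Q[T_i,T_j]$ contains all
forms of degree at least $2(e-r)-1$. Therefore $v$, and hence $\chi_\tau$, vanishes on
\[
PT_i^{2e-r}\mathcal M_{d-2e}\quad\text{and}\quad PT_j^{2e-r}\mathcal M_{d-2e}.
\]
Since $d-2e\ge5$, interpolation and the Chinese remainder theorem give an element of
$\mathcal M_{d-2e}$ that vanishes on $Z\setminus\{z\}$ but not at $z$. It follows that
$P(\bz)z_i^{2e-r}=P(\bz)z_j^{2e-r}=0$, as claimed.

\textbf{Step 2.} We bound $\rho(Z)$. Choose an integer $s\in[0,\#Z]$ such that
$L=T_i+sT_j$ is non-zero at every $z\in Z$ with $(z_i,z_j)\ne(0,0)$.
This is possible because each $z$ excludes at most one $s$.
Let $\mathcal B$ be the set of forms $h\in\Z[T_i,T_j]$ of degree $e$ with
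$|h|_1\le\frac18Y(1+\#Z)^{-d}$. If $\tau$ is short, then
$|\chi_\tau(L^{d-e}h)|_{\R/\Z}\le\frac18$ for all $h\in\mathcal B$. Hence
\[
\frac12\rho(Z)(\#\mathcal B)^2
\le\frac1{q(Z)}\sum_\tau\Bigl|\sum_{h\in\mathcal B}\ee\bigl(\chi_\tau(L^{d-e}h)\bigr)\Bigr|^2,
\]
where the outer sum is over all $\tau$. The right-hand side counts the pairs
$h,h'\in\mathcal B$ for which $L^{d-e}(h-h')$ vanishes on $Z$.
By the choice of $L$, such a pair has $h-h'\in\mathcal H$.
With \eqref{eq:H} and $r\le e/2$, we obtain
\[
\rho(Z)\le\frac{2\,\#\mathcal H}{\#\mathcal B}\ll Y^{-r+o(1)}\|P\|^{-e/2}.
\]

If $r\ge1$, we take $P_{ij}=P$. By Step 1, this case occurs for at least one pair $(i,j)$,
since $Z$ is not empty. In particular, $\rho(Z)\ll Y^{-1+o(1)}$.
If $r=0$, then $z_i=0$ for all $z\in Z$, and we take $P_{ij}=T_i$.
\end{proof}

Fix a choice of the forms $P_{ij}$ for each degenerate $Z$.
We call $Z$ \emph{linear} if all of them have degree one and norm at most $A^{1/(nd)}$.

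\begin{lemma}\label{lem:sum}
Let $Q\subset\cP(A)$ have $O(\log A/\log\log A)$ elements.
Consider the degenerate configurations all of whose points lie above $Q$.
\begin{enumerate}
\item
The sum of $\rho(Z)^n$ over those that are not linear is $\ll A^{-n-1/20+o(1)}$.
\item
There are $O(A)$ linear ones.
\item
If $Z$ is linear and the distinct primes below it have product at least $A$, then $Z$
consists of reductions of a single point $x\in\PP^n(\Q)$ with $H(x)\le A^{1/d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The forms $P_{ij}$ are non-zero modulo every $p$, so they have at most $(n+1)b^n$ common
zeros in $\PP^n(\F_p)$. A given family $(P_{ij})$ therefore arises from only $A^{o(1)}$
configurations above $Q$. There are $O(A^{(n+1)/d})$ families of linear forms of norm
at most $A^{1/(nd)}$, which proves (2).

For (1), we split dyadically according to $M\le\max\|P_{ij}\|<2M$.
By \eqref{eq:degree}, the number of families in this range is
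\[
\ll M^{(b+1)n(n+1)/2}\le M^{ne/8}.
\]
If some $P_{ij}$ has degree at least two, Lemma~\ref{lem:inverse} gives
\[
\rho(Z)\ll Y^{o(1)}\min(Y^{-2},Y^{-1}M^{-e/2})\le Y^{-3/2+o(1)}M^{-e/4},
\]
and these $Z$ contribute $O(Y^{-3n/2+o(1)})$ in total.
For the others, $M\gg A^{1/(nd)}$ and $\rho(Z)\ll Y^{-1+o(1)}M^{-e/2}$.
They contribute $O(Y^{-n+o(1)}A^{-3e/(8d)})$.
Since $3e/(8d)\ge1/10$, we obtain (1) from \eqref{eq:Y}.

For (3), note that the linear forms $P_{ij}$ have at most one common projective zero
over any field. Indeed, a two-dimensional space of solutions would project onto some
coordinate plane, on which $P_{ij}$ is non-zero.
Each $(n+1)$-minor of their coefficient matrix is divisible by all primes below $Z$
and is less than $A$ in absolute value, so it vanishes.
The forms thus have rank $n$ over $\Q$. Their common zero $x$ satisfies
$H(x)\le A^{1/d}$ by Hadamard's inequality. By uniqueness, every point of $Z$
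is a reduction of $x$.
\end{proof}

\subsection{Sieving with large moduli}

For $u\in\Gamma$, put
\[
\mathcal F_u\coloneqq\{f\in\V(A)\mid\text{$R_{p,u}(f)\ge1$ for all $p\in\cP(A)$}\}.
\]

\begin{proposition}\label{prop:key}
For each $u\in\Gamma$, there is a set $\mathcal A_u\subset\PP^n(\Q)$ of at most
$\log A$ points such that
\[
\#\Bigl(\mathcal F_u\setminus
\bigcup_{H(x)\le A^{1/d}}\ \bigcup_{a\in\mathcal A_u}\Lambda_{x,a}\Bigr)
\ll A^{N-n-1/20+o(1)},
\]
uniformly in $u$.
\end{proposition}

\begin{proof}
Write $u=(1:u_1:\dots:u_n)$. Put
\[
k=\lceil\kappa\log A/\log\log A\rceil,\qquad t=\lceil(\log A)^\eta\rceil,
\]
so that
\begin{equation}\label{eq:tk}
t^{k/3}\ge A^{n+2}.
\end{equation}
Choose disjoint subsets $\cP_1,\dots,\cP_k\subset\cP(A)$ with $t$ elements each,
and let $\cP'$ be their union. These primes exceed $\log A$.
So a non-zero integer of absolute value at most $A^s$ is divisible by at most $sk$ of them.

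\textbf{Step 1.} We define $\mathcal A_u$. Call $a\in\PP^n(\Q)$ \emph{popular} if
$H(a)\le A^3$ and $a\equiv u\pmod p$ for at least $kt^{2/3}$ primes $p\in\cP'$.
Two distinct popular points $a,a'$ share at most $6k$ such primes, since
$0<\|\ba\wedge\ba'\|\le A^6$. If there were $J=\lceil2t^{1/3}\rceil$ popular points,
inclusion--exclusion would give
\[
kt=\#\cP'\ge Jkt^{2/3}-3J^2k>kt.
\]
So there are fewer than $J$. Let $\mathcal A_u$ consist of the popular points and
$(1:\dots:1)$.

\textbf{Step 2.} We pass to residue classes that avoid the lattices $\Lambda_{x,a}$.
Call a class in $\V/\ell\V$ \emph{good} if its elements satisfy
$f(\bx)\wedge\ba\not\equiv0\pmod\ell$ whenever $H(x)\le A^{1/d}$ and $a\in\mathcal A_u$.
There are $O(A^{(n+1)/d}\log A)$ such pairs $(x,a)$.
If $f\in\V(A)\setminus\Lambda_{x,a}$, then $f(\bx)\wedge\ba$ is a non-zero vector of norm at
most $A^5$, so only $O(1)$ primes in $[A^{(n+2)/d},2A^{(n+2)/d}]$ divide it.
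Each $f$ that we have to count therefore lies in a good class for at least half of the
primes $\ell$ in this interval. It suffices to prove that, for every such $\ell$,
a good class contains
\begin{equation}\label{eq:goal}
\ll Y^NA^{-n-1/20+o(1)}
\end{equation}
elements of $\mathcal F_u$.

Fix a good class, with a representative $f^*$ whose coefficients lie in $[0,\ell)$.
Fix a Schwartz function $\psi\ge0$ on $\R$ such that $\psi\ge1$ on $[-2,2]$ and
$\widehat\psi$ is supported in $[-1,1]$. Let $g\in\V$ have independent random coefficients,
each equal to $s\in\Z$ with probability proportional to $\psi(s/Y)$.
Put $f=f^*+\ell g$. Every element of $\V(A)$ in our class is taken by $f$
with probability $\gg Y^{-N}$.

\textbf{Step 3.} We evaluate the basic correlations. For $z\in\PP^n(\F_p)$, put
\[
\xi_z(f)\coloneqq1_{f(\bz)\in C_u}-p^{-n}
=p^{-n}\sum_{(\tau_1,\dots,\tau_n)\in\F_p^n\setminus\{0\}}
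\ee\Bigl(\frac1p\sum_{i=1}^n\tau_i\bigl(f_i(\bz)-u_if_0(\bz)\bigr)\Bigr).
\]
For a configuration $Z$, put $\xi_Z=\prod_{z\in Z}\xi_z$, so that $|\xi_Z|\le1$.
Expanding the product expresses $q(Z)^n\xi_Z$ as a sum of characters of $\V$.
They are indexed by the $n$-tuples $\tau^{(1)},\dots,\tau^{(n)}\in\prod_z\F_{p_z}$
such that, for each $z$, some $\tau^{(i)}_z$ is non-zero.
For $1\le i\le n$, the character depends on $g_i$ through the factor
$\ee(\chi_{\ell\tau^{(i)}}(g_i))$.
By Poisson summation, this factor has mean zero unless $\ell\tau^{(i)}$ is short.
Since $\ell\notin\cP(A)$, we conclude that for non-empty $Z$,
\begin{equation}\label{eq:correlation}
|\E\xi_Z|\le\rho(Z)^n,\qquad\text{and $\E\xi_Z=0$ unless $Z$ is degenerate.}
\end{equation}

\textbf{Step 4.} We construct the weight. For $j\le6$, we have
\[
\binom{R_{p,u}}{j}=\sum_{\substack{Z\subset\PP^n(\F_p)\\ \#Z=j}}\ \prod_{z\in Z}(\xi_z+p^{-n}).
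\]
This is a linear combination of the $\xi_Z$ with $\#Z\le j$. The coefficients are $O(1)$,
and the constant term is $1/j!+O(1/p)$. The resulting expansion of $\beta(R_{p,u})$
has constant term $c_p=\frac13+O(1/p)$. Put
\[
w_p\coloneqq1-\beta(R_{p,u})/c_p.
\]
By \eqref{eq:beta}, we have $w_p\ge1$ on $\mathcal F_u$.
The function $w_p$ is a combination of the $\xi_Z$ with $1\le\#Z\le3$.
Its square is a polynomial of degree six in $R_{p,u}$, so it is a combination of the $\xi_Z$
with $\#Z\le6$. In both cases the coefficients are $O(1)$.

Define $W$ and $W_{\bp}$ by \eqref{eq:weight}. Then $W\ge0$ everywhere and $W\ge1$ on
$\mathcal F_u$, so \eqref{eq:goal} will follow from
\begin{equation}\label{eq:EW}
\E W\ll A^{-n-1/20+o(1)}.
\end{equation}
Each $W_{\bp}$ is a combination, with coefficients $A^{o(1)}$, of functions $\xi_Z$
with $Z$ lying above the primes in $\bp$. These sets $Z$ are configurations, because
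$q(Z)\le(\log A)^{12k}\le Y^b$ by \eqref{eq:Y}.
Moreover, each of them has a point above $p_j$ and a point above $p_j'$
whenever $p_j\ne p_j'$.

\textbf{Step 5.} We prove \eqref{eq:EW}. By \eqref{eq:correlation} and
Lemma~\ref{lem:sum}(1), the non-empty configurations that are not linear contribute
$O(A^{-n-1/20+o(1)})$ to each $\E W_{\bp}$.

The proportion of $\bp$ with $p_j=p_j'$ for at least $k/2$ indices is at most
$2^kt^{-k/2}$. For these $\bp$, we bound the empty and the linear configurations trivially.
By Lemma~\ref{lem:sum}(2) and \eqref{eq:tk}, they contribute $O(A^{-n-1+o(1)})$ to $\E W$.

For any other $\bp$, each $Z$ that occurs has points above more than $k$ primes,
whose product is at least $A$. By Lemma~\ref{lem:sum}(3), a linear $Z$ then consists
of reductions of a point $x$ with $H(x)\le A^{1/d}$.
For given $\bp$ and $x$, there are at most $2^k$ such $Z$, and each satisfies
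\[
|\xi_Z|\le\prod_{j\colon p_j\ne p_j'}|\xi_{x\bmod p_j}|.
\]
By the inequality of arithmetic and geometric means, the average of the right-hand side
over all $\bp$ is at most
\begin{equation}\label{eq:average}
\prod_{j=1}^k\Bigl(\frac1t+\frac1t\sum_{p\in\cP_j}|\xi_{x\bmod p}(f)|\Bigr)
\le\Bigl(\frac1t+\frac1{kt}\sum_{p\in\cP'}|\xi_{x\bmod p}(f)|\Bigr)^k.
\end{equation}
This average is also at most $1$, and the event $\|f\|>A^2$ has probability $O(A^{-n-2})$.

Suppose that $\|f\|\le A^2$, so that $\|f(\bx)\|\le A^3$.
Since our class is good, we have $f(\bx)=s\ba$ with an integer $s\ne0$ and a point $a$
that is not popular. If $f(\bx)\in C_u$ modulo $p$, then $p\mid s$ or $a\equiv u\pmod p$.
This happens for at most $3k+kt^{2/3}$ primes in $\cP'$.
As $p^{-n}\le1/t$, the right-hand side of \eqref{eq:average} is at most
\[
(t^{-1/3}+5/t)^k\le A^{-n-2+o(1)}.
\]
There are $O(A)$ points $x$, so the remaining contribution to $\E W$ is
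$O(A^{-n-1+o(1)})$. This proves \eqref{eq:EW}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Asymptotic formula for \texorpdfstring{$\#\Vint(A;\Q,S)$}{Vint(A)}}

We write $\Vint(A)=\Vint(A;\Q,S)$. Proposition~\ref{prop:key} places almost all of its
elements in the lattices $\Lambda_{x,a}$. It remains to discard the points $a$ that are
large or that do not belong to $\Gamma$. We do this by sieving inside $\Lambda_{x,a}$.
Put $\sigma=\eta/(20(n+2))$.

\subsection{Bounding the contribution of large values}

\begin{lemma}\label{lem:tail}
If $M$ is sufficiently large and $M\le A^\sigma$, then
\[
\sum_{H(x)\le A^{1/d}}\ \sum_{M<H(a)\le2M}\#\bigl(\Vint(A)\cap\Lambda_{x,a}\bigr)
\ll M^{-1/2}A^{N-n}.
\]
\end{lemma}

\begin{proof}
Put $B=M^{5(n+2)/\eta}\le A^{1/4}$. By \eqref{eq:classes}, the elements of $\Gamma$ fall into
$M^{o(1)}$ classes modulo the primes in $\cP(B)$. Call $a$ exceptional if, for some class $u$,
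we have $a\equiv u\pmod p$ for more than three quarters of these primes.
Two distinct points of height at most $2M$ are congruent modulo only $O(\log M)$ primes,
which is less than $\frac12\#\cP(B)$. So each class gives at most one exceptional $a$.
By \eqref{eq:upper}, the exceptional points contribute $O(M^{-1+o(1)}A^{N-n})$.

Suppose that $a$ is not exceptional. For each class $u$, Lemma~\ref{lem:local2} applies
at a quarter or more of the primes in $\cP(B)$. By Lemma~\ref{lem:lattice}, we have
$\lambda(\Lambda_{x,a})\le A^{1/2}\le A/B^2$.
Using Lemmas~\ref{lem:reduction} and~\ref{lem:sieve} and summing over the classes, we get
\[
\#\bigl(\Vint(A)\cap\Lambda_{x,a}\bigr)
\ll M^{-n-2+o(1)}\frac{A^{N-n}}{\|\nu(\bx)\|^nH(a)}.
\]
We conclude by summing over $x$ and over the $O(M^{n+1})$ points $a$.
\end{proof}

\subsection{Values that are not units}

\begin{lemma}\label{lem:nonunit}
For fixed $x,a\in\PP^n(\Q)$ with $a\notin\Gamma$, we have
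\[
\#\bigl(\Vint(A)\cap\Lambda_{x,a}\bigr)=o(A^{N-n}).
\]
\end{lemma}

\begin{proof}
We first find $F$ and $\mathcal C$ such that $a\not\equiv u\pmod p$ for all $u\in\Gamma$
and all large $p$ with Frobenius class $\mathcal C$.
If some coordinate of $a$ is zero, we take $F=\Q$.
Otherwise, some ratio $\alpha=a_i/a_j$ has non-zero valuation $v$ at a prime $p_0\notin S$.
Choose a prime $r\nmid p_0v$. Let $F_0$ be generated by all $r$-th roots of all $S$-units,
and put $F=F_0(\alpha^{1/r})$. Both fields are Galois over $\Q$,
and $p_0$ ramifies in $F$ but not in $F_0$.
Let $\mathcal C$ be the class of a non-trivial element of $\operatorname{Gal}(F/F_0)$.
Modulo a large prime with this Frobenius class, every $S$-unit is an $r$-th power
and $\alpha$ is not. So $F$ and $\mathcal C$ have the required property.

Now apply Lemma~\ref{lem:primes} to $F$ and $\mathcal C$, with $B=A^{1/3}$.
By \eqref{eq:classes}, the group $\Gamma$ has $A^{o(1)}$ classes modulo the resulting primes.
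Lemma~\ref{lem:local2} applies to every class at every one of these primes.
By Lemmas~\ref{lem:reduction} and~\ref{lem:sieve}, the number in question is
$O_{x,a}(A^{N-n-\gamma})$ for some $\gamma>0$ depending on $F$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
By Lemma~\ref{lem:reduction} and \eqref{eq:classes}, the set $\Vint(A)$ is covered by
$A^{o(1)}$ of the sets $\mathcal F_u$. Proposition~\ref{prop:key} therefore gives a set
$\mathcal A$ of $A^{o(1)}$ points such that all but $o(A^{N-n})$ elements of $\Vint(A)$
lie in some $\Lambda_{x,a}$ with $H(x)\le A^{1/d}$ and $a\in\mathcal A$.

Fix a large $M_0$. We discard four kinds of pairs $(x,a)$.
\begin{itemize}
\item
By \eqref{eq:upper}, those with $H(a)>A^\sigma$ contribute $O(A^{N-n-\sigma+o(1)})$.
\item
By Lemma~\ref{lem:tail}, those with $M_0<H(a)\le A^\sigma$ contribute
$O(M_0^{-1/2}A^{N-n})$.
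\item
By \eqref{eq:upper}, those with $H(a)\le M_0<H(x)$ contribute
\[
\ll M_0^{n}\cdot M_0^{n+1-dn}A^{N-n}\le M_0^{-1}A^{N-n}.
\]
\item
By Lemma~\ref{lem:nonunit}, those with $H(x),H(a)\le M_0$ and $a\notin\Gamma$
contribute $o(A^{N-n})$.
\end{itemize}

Consider now all pairs with $H(x),H(a)\le M_0$ and $a\in\Gamma$.
Every $f\in\Lambda_{x,a}(A)$ with $f(\bx)\ne0$ belongs to $\Vint(A)$.
The condition $f(\bx)=0$ defines a sublattice of smaller rank.
The intersection of the lattices of two different pairs also has smaller rank,
because the values of $f$ at distinct points are independent.
By \eqref{eq:ball} and Lemma~\ref{lem:lattice}, we obtain
\[
\frac{\#\Vint(A)}{A^{N-n}}
=\sum_{H(x)\le M_0}\ \sum_{\substack{a\in\Gamma\\ H(a)\le M_0}}
\frac{V_{N-n}}{\|\nu(\bx)\|^nH(a)}+O(M_0^{-1/2})+o(1),
\]
where the implicit constant does not depend on $M_0$.
We let $A\to\infty$ and then $M_0\to\infty$.
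\end{proof}

\begin{remark}
The formula is unchanged if we count only those $f$ that define $n+1$ smooth hypersurfaces
with normal crossings. The other tuples lie in a proper closed subset that is invariant
under linear changes of the variables and under scaling of each $f_i$.
Over $\mathbb C$, these operations permute the spaces $\{f\mid f(\bx)\in\mathbb C\ba\}$ with
$a\in G$ transitively, and every tuple of non-zero forms lies in one of them.
So the closed subset contains none of these spaces, and it meets each $\Lambda_{x,a}(A)$
with $a\in\Gamma$ in $o(A^{N-n})$ points.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
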